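\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bl}{\bar{\lambda}}
\DeclareMathOperator{\area}{Area}

\begin{document}

\title[Maximizing monotone spectral functionals]{Existence of metrics maximizing monotone functionals of the Laplace spectrum on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Karpukhin, Petrides and Stern proved that a cross-cap or a handle strictly increases the supremum of the first normalized Laplace eigenvalue, and deduced that this supremum is attained on every closed surface. We extend both statements to any finite number of eigenvalues simultaneously, and to increasing functionals of the entire spectrum under a decay condition whose exponent cannot be lowered. For example, every closed surface, orientable or not, carries a maximizer of $\bl_1+\dots+\bl_m$ for each $m$. For each $t>0$ it also carries a smooth unit-area metric, with no conical singularities, that minimizes the heat trace at time $t$. The strict inequalities come from an explicit local surgery, which applies to an arbitrary metric.
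\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected surface. A smooth metric $g$ on $M$ determines the eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ of $\Delta_g=d^*d$, and with them the normalized spectrum
\[
\bl(g)=(\bl_k(g))_{k\geq1},\qquad \bl_k(g):=\lambda_k(g)\area(M,g).
\]
Each $\bl_k$ is bounded above in terms of $M$ and $k$~\cite{Kor}. The study of $\Lambda_1(M):=\sup_g\bl_1(g)$ began with Hersch~\cite{Hersch}, and Nadirashvili~\cite{Nad} tied it to minimal surfaces in spheres. Petrides~\cite{Pet1} and Matthiesen--Siffert~\cite{MS} reduced the existence of maximizers to strict inequalities between different topologies. After partial results in~\cite{KKMS} and the solution of the orientable case in~\cite{PetNew}, the problem was settled as follows.

\begin{theorem}[Karpukhin--Petrides--Stern~\cite{KPS}]\label{kps.thm}
Both $\Lambda_1(M\#\RP^2)$ and $\Lambda_1(M\#\T^2)$ exceed $\Lambda_1(M)$, and $\Lambda_1(M)$ is attained by a metric that is smooth away from finitely many conical singularities.
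\end{theorem}

Less is known when several eigenvalues are involved. On orientable surfaces, Petrides~\cite{PetNew} obtained optimal metrics for a class of $C^1$ monotone functions of finitely many eigenvalues, under condition (a) of Corollary~\ref{fin.cor} below. His method does not treat cross-caps. The cross-cap argument of~\cite{KPS} depends on a min-max characterization from~\cite{KS} which is particular to the lowest eigenvalues. The optimization of infinitely many eigenvalues is proposed in~\cite{PetReg}, where regularity estimates are developed as a step towards it.

Our first result concerns the joint range of $m$ eigenvalues. On a surface with $n$ components we list the eigenvalues so that $\lambda_0=\dots=\lambda_{n-1}=0$.

\begin{theorem}\label{fin.thm}
Let $M$ be a closed surface and let $m\geq1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is $\eps=\eps(M,m)>0$ such that, for every metric $g$ on $M$, each of $M\#\RP^2$ and $M\#\T^2$ carries a smooth metric $g'$ with
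\[
\bl_k(g')\geq\bl_k(g)+\eps\qquad\text{for all }k=1,\dots,m.
\]
\item Let $g_j$ be metrics on $M$ with $\bl_k(g_j)\to b_k$ for $k\leq m$. Then there are a decomposition $M\approx X_1\#\cdots\#X_n$ and a metric $g$ on $X_1\sqcup\dots\sqcup X_n$, smooth away from finitely many conical singularities, with $\bl_k(g)\geq b_k$ for all $k\leq m$. If $b_1>0$, then $n=1$, so that $g$ is a metric on $M$.
\end{enumerate}
\end{theorem}

The case $m=1$ is Theorem~\ref{kps.thm}, which our proof does not use. Disconnected surfaces must be allowed when $b_1=0$, since $\bl_2$ has no maximizer on $\Sph^2$~\cite{KNPP1}. Theorem~\ref{fin.thm} yields an existence result in the spirit of the Buttazzo--Dal Maso theorem for Euclidean domains~\cite{BDM}.

\begin{corollary}\label{fin.cor}
Let $F\colon[0,\infty)^m\to[-\infty,\infty)$ be continuous and nondecreasing in each variable. Suppose that either
\begin{enumerate}[label=\textup{(\alph*)}]
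\item $\sup_gF(\bl_1,\bl_2,\dots,\bl_m)>\sup_gF(0,\bl_2,\dots,\bl_m)$, or
\item $F$ is locally Lipschitz and $\partial_1F$ has a positive lower bound on each compact set.
\end{enumerate}
Then $\sup_gF(\bl_1,\dots,\bl_m)$ is attained by a metric on $M$ that is smooth away from finitely many conical singularities.
\end{corollary}

We turn to the whole spectrum. Let $\cA$ be the set of nondecreasing sequences $a=(a_k)_{k\geq1}$ in $[0,\infty]$, with the termwise order and the product topology. Given $p>1$, put
\[
\omega(t):=(1+t)^{-p},\qquad \cA_p:=\Big\{a\in\cA\;\Big|\;\sum_k\omega(a_k)<\infty\Big\}.
\]
We say that $F\colon\cA_p\to\R$ is \emph{increasing of order $p$} if there are a constant $L$ and continuous functions $\kappa_k\colon[0,\infty)\to(0,\infty)$ such that, whenever $a\leq b$,
\begin{equation}\label{order}
\sum_k\int_{a_k}^{b_k}\kappa_k(t)\,dt\leq F(b)-F(a)\leq L\sum_k\big(\omega(a_k)-\omega(b_k)\big).
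\end{equation}
No differentiability or convexity is required. The basic example is $F(a)=-\sum_kf(a_k)$, where $f\in C^1[0,\infty)$, $f(\infty)=0$ and $0<-f'(t)\leq C(1+t)^{-p-1}$.

\begin{theorem}\label{inf.thm}
Let $F$ be increasing of order $p>2$, and put $\cF(M):=\sup_gF(\bl(g))$. Then for every closed surface $M$,
\[
\cF(M\#\RP^2)>\cF(M),\qquad \cF(M\#\T^2)>\cF(M).
\]
Moreover, $\cF(M)$ is attained by a metric $\rho g_0$ on $M$, where $g_0$ is smooth and $\rho$ is H\"older continuous and strictly positive. If $F$ is increasing of every order, then $\rho$ is smooth.
\end{theorem}

In particular, for every $t>0$ the heat trace $\sum_ke^{-t\lambda_k(g)}$ has a smooth minimizer among unit-area metrics on $M$. This contrasts with $\bl_1$, whose maximizers in genus two have conical singularities~\cite{NS}. The threshold $2$ cannot be lowered.

\begin{theorem}\label{sharp.thm}
For each $p\in(1,2)$ there is a functional $F$, increasing of order $p$, such that on no closed surface is $\cF(M)$ attained by a metric $\rho g_0$ with $g_0$ smooth and $\rho\geq0$ continuous.
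\end{theorem}

We do not know whether Theorem~\ref{inf.thm} holds at the endpoint $p=2$.

The strict inequalities in~\cite{KKMS,PetNew,KPS} are proved by contradiction. Earlier attempts at a direct construction had gaps, and Petrides~\cite{PetNew} points out that it was unclear whether one exists for every initial metric. We give such a construction. Remove a small square, and identify its opposite sides either by translations, producing a handle, or by the antipodal map, producing a cross-cap. In both cases, any extension across the square of a function on the new surface has gradient of mean zero there. As a result, the surgery adds energy proportional to $|d\phi|^2$ at the center of the square. This is closely related to the special role of odd functions in~\cite{KPS}. The gain affects at most two directions in each eigenspace. We then use the identity $\frac12\Delta\phi^2=\lambda\phi^2-|d\phi|^2$ to exchange it for additional area, which raises the normalized eigenvalues together.

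The other ingredients are a compactness statement and a regularity theorem for maximizing measures. The first follows the bubbling analysis familiar from~\cite{KNPP2,PetVar}. For the second we use a penalization whose Euler--Lagrange equation is an anisotropic form of the Ginzburg--Landau system of~\cite{KS}. A gradient bound for sums of eigenfunctions, Lemma~\ref{grad.lem}, controls the high frequencies both there and in the surgery.

\section{Eigenvalues of measures and densities}\label{prelim}

Throughout, $X=X_1\sqcup\dots\sqcup X_n$ is a finite union of closed surfaces with a conformal structure. We fix a smooth conformal metric $g_0$, with Laplacian $\Delta$ and area element $dv$. We write $D(u)=\int_X|du|^2\,dv$, and $D_U(u)$ for the energy on a subset $U$. Following Kokarev~\cite{Kok}, for a nonzero finite measure $\mu$ without atoms we set
\[
\lambda_k(\mu):=\inf_{\substack{V\subset C^\infty(X)\\ \dim V=k+1}}\ \sup_{u\in V\setminus\{0\}}\frac{D(u)}{\int u^2\,d\mu},\qquad \bl_k(\mu):=\mu(X)\lambda_k(\mu).
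\]
A quotient with zero denominator is read as $+\infty$, so components of measure zero can be discarded. These numbers are finite, and they are upper semicontinuous under weak convergence of measures. We write $\lambda(\mu)=(\lambda_k(\mu))_{k\geq1}$.

Suppose that $\mu=\rho\,dv$ has bounded density and charges every component, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. This space has an orthonormal basis of $C^1$ functions $\phi_k$ with $\Delta\phi_k=\lambda_k\rho\phi_k$. Comparison with $g_0$ gives
\begin{equation}\label{weyl}
1+\lambda_k\geq ck,\qquad c=c(g_0,\|\rho\|_\infty)>0.
\end{equation}
By Rellich's theorem, each eigenvalue converges when uniformly bounded densities converge weakly to $\rho$. In view of \eqref{weyl}, the numbers $\omega(\lambda_k)$ then converge in $\ell^1$. In particular, the value at a bounded density of any functional from the introduction is a limit of its values at smooth metrics.

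For $\Lambda\geq1$, let $V_\Lambda$ be the span of the $\phi_k$ with $\lambda_k\leq\Lambda$. Projection in $L^2(\mu)$ splits each element of $W^{1,2}(X)$ as $v+w$, where
\begin{equation}\label{split}
v\in V_\Lambda,\qquad D(v,w)=0,\qquad \Lambda\|w\|^2\leq D(w),\qquad \|w\|_{W^{1,2}}^2\leq CD(w).
\end{equation}

\begin{lemma}\label{grad.lem}
Let $\rho\leq R$ with $R\geq1$, and let $u\in V_\Lambda$ with $\|u\|=1$. Then
\begin{equation}\label{grad}
\|du\|_\infty\leq C(X,g_0)\,\Lambda\sqrt R.
\end{equation}
For $0<\theta<1$, with constants depending also on $\theta$, $R$ and $\min_i\mu(X_i)$,
\begin{equation}\label{holder}
\|u\|_{C^{0,\theta}}\leq C\Lambda^{(1+\theta)/2},\qquad \|u\|_{C^{1,\theta}}\leq C\Lambda^{1+2\theta}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Delta u=\rho f$ with $f\in V_\Lambda$, $\|f\|\leq\Lambda$ and $D(f)\leq\Lambda^3$, while $D(u)\leq\Lambda$. Work in an isothermal chart centered at a given point. Let $B$ be the disk of radius $r=r_0(\Lambda R)^{-1/2}$, where $r_0$ depends only on $g_0$. Subtracting from $u$ the Newtonian potential of its Laplacian on $B$, and applying the mean value property, we get
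\[
|du(0)|\leq Cr^{-1}D(u)^{1/2}+C\int_B\frac{\rho|f|}{|y|}\,dy.
\]
The first term is at most $C\Lambda\sqrt R$. Let $\bar f$ be the Euclidean mean of $f$ on $B$. The H\"older and Sobolev--Poincar\'e inequalities give
\[
\int_B\frac{\rho|f-\bar f|}{|y|}\,dy\leq CRrD(f)^{1/2}\leq C\Lambda\sqrt R
\]
and
\[
|\bar f|\,\mu(B)^{1/2}\leq\|f\|+C\sqrt R\,rD(f)^{1/2}\leq C\Lambda.
\]
By rearrangement,
\begin{equation}\label{rearr}
\int_B\frac{\rho}{|y|}\,dy\leq C\sqrt{R\,\mu(B)}.
\end{equation}
These three estimates prove \eqref{grad}.

Interpolating \eqref{grad} with $D(u)\leq\Lambda$ gives $\|u\|_{W^{1,q}}\leq C\Lambda^{1-1/q}$ for $q>2$. Morrey's inequality then gives the first bound in \eqref{holder}. Applied to $f$, that bound shows $\|\Delta u\|_\infty\leq C\Lambda^2$, so $\|u\|_{C^{1,\theta}}\leq C\Lambda^2$. This suffices for $\theta\geq\frac12$. For smaller $\theta$, interpolate between $C^1$ and $C^{1,1/2}$.
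\end{proof}

As $u$ is an arbitrary unit vector of $V_\Lambda$, the same bounds hold for the vector-valued map $(\phi_k)_{\lambda_k\leq\Lambda}$. For $p>2$, summation over dyadic ranges of eigenvalues therefore gives the pointwise estimates
\begin{equation}\label{tail}
\sum_{\lambda_k>\Lambda}\omega(\lambda_k)|d\phi_k|^2\leq CR\Lambda^{2-p},\qquad
\sum_{\lambda_k>\Lambda}\omega(\lambda_k)\phi_k^2\leq C'\Lambda^{2-p}.
\end{equation}
Here $C=C(X,g_0,p)$, and $C'$ depends also on $R$ and $\min_i\mu(X_i)$.

\begin{lemma}\label{moll.lem}
Let $\mu$ be a probability measure without atoms that charges every component, and suppose $\lambda(\mu)\not\equiv0$. Then $\lambda_n(\mu)>0$. Moreover, $\mu$ is a weak limit of probability measures $\mu_j$ with bounded densities such that $\lambda_k(\mu_j)\to\lambda_k(\mu)$ for every $k$.
\end{lemma}

\begin{proof}
Write $B(u)=\int u^2\,d\mu$, and take $0<\lambda<\lambda_k(\mu)$ for some $k$. Every point $x$ has a neighborhood $U$ such that $\lambda B\leq D$ on $C_c^\infty(U)$; compare~\cite{Kok,KNPP2}. Indeed, a function violating this inequality still violates it after a logarithmic cutoff near $x$, because $\mu(\{x\})=0$. If no such $U$ existed, we would obtain $k+1$ violating functions with disjoint supports, which is impossible.

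A partition of unity now shows that $B$ extends to a bounded form on $W^{1,2}(X)$. By the Poincar\'e inequality, $\lambda_n(\mu)>0$ and $D+B$ is an equivalent inner product on $W^{1,2}(X)$. Represent $B$ by a self-adjoint operator for this inner product. Its spectral projection for the interval $((1+\lambda)^{-1},1]$ has rank at most $k$. Hence there are $\ell_1,\dots,\ell_k\in W^{1,2}(X)^*$ with
\begin{equation}\label{finrank}
\lambda B(u)\leq D(u)+\sum_{i=1}^k\ell_i(u)^2.
\end{equation}

Choose vector fields $Y_1,\dots,Y_N$ spanning each tangent space, and let $\varphi_y$ be the time-one flow of $\sum y_iY_i$. Put $\mu_j=\int(\varphi_y)_*\mu\;\eta_j(y)\,dy$, where $\eta_j$ is a smooth approximate identity on $\R^N$ with shrinking support. Then $\mu_j\to\mu$ weakly. Each $\mu_j$ has bounded density, since $y\mapsto\varphi_y(x)$ is a submersion near $0$.

As $y\to0$, we have $D(u\circ\varphi_y)\leq(1+o(1))D(u)$. Also $\ell_i(\,\cdot\circ\varphi_y)\to\ell_i$ in norm, because smooth functions are dense in $W^{1,2}(X)^*$. On $\bigcap_i\ker\ell_i$, inequality \eqref{finrank} gives $\|u\|_{W^{1,2}}^2\leq CD(u)$. Applying \eqref{finrank} to $u\circ\varphi_y$ and averaging in $y$, we get $\lambda\int u^2\,d\mu_j\leq(1+o(1))D(u)$ on this subspace. Thus $\liminf_j\lambda_k(\mu_j)\geq\lambda$. Since $k$ and $\lambda$ were arbitrary, upper semicontinuity finishes the proof.
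\end{proof}

\section{Attaching cross-caps and handles}\label{surgery}

For smooth metrics, the outcome of this section is the following.

\begin{theorem}\label{local.thm}
Let $g$ be a smooth metric on a closed surface $M$, let $U\subset M$ be an open disk, and let $m\geq1$. After attaching either a cross-cap or a handle inside $U$, there is a smooth metric $g'$, equal to $g$ outside $U$, with $\bl_k(g')>\bl_k(g)$ for $k=1,\dots,m$.
\end{theorem}

We need a quantitative version for densities. Fix a probability measure $\mu=\rho\,dv$ on $X$ with bounded density, charging every component, and write $\lambda_k=\lambda_k(\mu)$. We may take $g_0$ to be Euclidean near any finitely many given points. Around such a point remove the square $Q=(-r,r)^2$, and consider three gluings:
\begin{itemize}
\item identifying $z$ with $-z$ on $\partial Q$ attaches a \emph{cross-cap};
\item identifying opposite sides of $Q$ by translations attaches a \emph{handle};
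\item identifying isometrically the boundaries of two squares in different components forms their connected sum along a \emph{neck}.
\end{itemize}
Near the seams the resulting surface $X'$ is flat, apart from cone points of angle $3\pi$ or $6\pi$, so it has a natural conformal structure. Since these angles exceed $2\pi$, a bounded density on $X\setminus Q$ is also bounded with respect to a smooth conformal metric on $X'$. For a cross-cap or a handle, every smooth function $u$ on $X'$ satisfies
\begin{equation}\label{flux}
\int_{\partial Q}u\,\nu\,ds=0\in\R^2,
\end{equation}
because the outer normals $\nu$ at identified points are opposite.

\begin{proposition}\label{surg.prop}
Suppose that $\rho$ is continuous and positive near $x_0$, and let $p>2$ and $\eps>0$. Let $X'$ be obtained by attaching a cross-cap or a handle at $x_0$. There is a smooth function $h$, supported in an arbitrarily small neighborhood of $x_0$, with the following property. For all small $r$, the measure $\mu'=(\rho+4r^2h)\,dv$ on $X'$ has mass $t\in(1,2)$, and
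\begin{equation}\label{surg}
\sum_k\big(\omega(\lambda_k(\mu'))-\omega(\lambda_k)\big)_+\leq\eps\,(t-1).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{local.thm}]
Scale $g$ to unit area and apply the proposition with $p=3$ at a point of $U$. By \eqref{surg}, $\lambda_k(\mu')\geq\lambda_k-C_k\eps(t-1)$, with $C_k$ depending only on $\lambda_k$. For small $\eps$ it follows that $t\lambda_k(\mu')>\lambda_k$ for $1\leq k\leq m$. Now approximate the density by smooth positive ones, without changing it outside $U$.
\end{proof}

\subsection{An energy inequality across the square}

Let $Q$ now denote the union of finitely many squares of side $2r$ with fixed centers. For $u\in W^{1,2}(X\setminus\overline Q)$, let $\hat u$ be its harmonic extension to $X$. By scale invariance of the energy,
\begin{equation}\label{ext}
D(\hat u)\leq CD_{X\setminus Q}(u),
\end{equation}
with $C$ independent of $r$. Split $\hat u=v+w$ as in \eqref{split}. On each square let $\xi$ be the mean of $dv$, and put $e^2=\int_Q|dv-\xi|^2$.

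\begin{lemma}\label{energy.lem}
There are constants $c\in(0,1)$ and $C$, independent of $r$ and $\Lambda$, such that
\begin{equation}\label{crude.en}
D_{X\setminus Q}(u)\geq D(v)-CD_Q(v)+cD(w).
\end{equation}
If $Q$ is a single square and $u$ satisfies \eqref{flux}, then
\begin{equation}\label{fine.en}
D_{X\setminus Q}(u)\geq D(v)+D_Q(v)-Ce^2+cD(w).
\end{equation}
\end{lemma}

\begin{proof}
Since $D(v,w)=0$,
\begin{equation}\label{expand}
D_{X\setminus Q}(u)=D(v)-D_Q(v)-2D_Q(v,w)+D_{X\setminus Q}(w).
\end{equation}
We have $w=\hat w+(\hat v-v)$, and $D_Q(\hat v-v)\leq e^2$ because linear functions are harmonic. So \eqref{ext} gives $D_{X\setminus Q}(w)\geq2cD(w)-Ce^2$ for some $c>0$. As $e^2\leq D_Q(v)$, Young's inequality yields \eqref{crude.en}.

Under \eqref{flux}, the divergence theorem gives $\int_Qd\hat u=0$. Therefore
\[
D_Q(v,\hat u)=\int_Q(dv-\xi)\cdot(dv+dw)\leq e^2+eD(w)^{1/2}.
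\]
The two middle terms of \eqref{expand} add up to $D_Q(v)-2D_Q(v,\hat u)$, and \eqref{fine.en} follows.
\end{proof}

\begin{lemma}\label{crude.lem}
Let $X'$ be obtained by finitely many gluings of the three kinds, and let $\mu'\leq(1+C_0r^2)\mu$ on $X\setminus Q$. For small $r$, with constants independent of $r$ and $k$,
\begin{equation}\label{crude}
\lambda_k(\mu')\geq\max\big\{c\lambda_k,\ \lambda_k-Cr^2(1+\lambda_k)^2\big\}.
\end{equation}
Consequently
\begin{equation}\label{domin}
\omega(\lambda_k(\mu'))-\omega(\lambda_k)\leq Cr^2(1+\lambda_k)^{1-p}.
\end{equation}
If $X'$ is connected, then $\lambda_1(\mu')\geq cr$.
\end{lemma}

\begin{proof}
The bound $\lambda_k(\mu')\geq c\lambda_k$ follows from \eqref{ext}. For the other, take $\Lambda=(1+\lambda_k)/c$ with $c$ as in Lemma~\ref{energy.lem}, and impose on $u$ the $k$ conditions $\hat u\perp\phi_0,\dots,\phi_{k-1}$. By \eqref{crude.en} and \eqref{grad},
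\[
D_{X\setminus Q}(u)\geq(\lambda_k-Cr^2\Lambda^2)\|v\|^2+\lambda_k\|w\|^2,
\]
while $\int u^2\,d\mu'\leq(1+C_0r^2)(\|v\|^2+\|w\|^2)$. This proves \eqref{crude}, and \eqref{domin} follows from the mean value theorem.

Let $m_i$ be the mean of $\hat u$ on $X_i$. The mean of $\hat u$ over a square in $X_i$ differs from $m_i$ by at most
\[
Cr^{-1/2}\|\hat u-m_i\|_{L^4(X_i)}\leq Cr^{-1/2}D(\hat u)^{1/2}.
\]
It differs from the mean over the boundary of that square by at most $CD(\hat u)^{1/2}$. The boundary means agree across each neck. If $X'$ is connected, we conclude that $\int(u-m_1)^2\,d\mu'\leq Cr^{-1}D(\hat u)$, and \eqref{ext} gives the last claim.
\end{proof}

\subsection{Proof of Proposition~\ref{surg.prop}}

Put $\tau=4r^2$ and $\rho_0=\rho(x_0)$. For now let $h$ be any smooth function supported in a closed disk about $x_0$ on which $\rho$ is continuous and positive. For small $r$, $\mu'$ is a nonnegative measure to which Lemma~\ref{crude.lem} applies, and
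\begin{equation}\label{mass}
t=1+\tau\Big(\int h-\rho_0\Big)+o(\tau).
\end{equation}
On the eigenspace of each eigenvalue $\lambda$, consider the quadratic form
\[
q(v)=|dv(x_0)|^2+\lambda\rho_0v(x_0)^2-\lambda\int hv^2.
\]
List its eigenvalues in increasing order as $q_k$, where $k$ runs over the indices with $\lambda_k=\lambda$. We claim that for each fixed $k$,
\begin{equation}\label{first.order}
\lambda_k(\mu')\geq\lambda_k+\tau q_k+o(\tau).
\end{equation}

Fix $\Lambda>2(1+\lambda_k)/c$. Since $V_\Lambda$ is a finite-dimensional subspace of $C^1$, inequality \eqref{fine.en} gives
\[
D_{X\setminus Q}(u)\geq\Big[D(v)+\tau|dv(x_0)|^2-o(\tau)\|v\|^2\Big]+cD(w).
\]
For the denominator, we have
\[
\int u^2\,d\mu'=\|v\|^2+\|w\|^2-\int_Q(v+w)^2\,d\mu+\tau\int_{X\setminus Q}h(v+w)^2.
\]
The terms containing $vw$ are bounded by
\[
Cr^{3/2}\|v\|\|w\|_{L^4}\leq r^{5/2}\|v\|^2+Cr^{1/2}D(w).
\]
Hence, for small $r$,
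\[
\int u^2\,d\mu'\leq\Big[\|v\|^2+\tau\Big(\int hv^2-\rho_0v(x_0)^2\Big)+o(\tau)\|v\|^2\Big]+\frac2\Lambda D(w).
\]
The two brackets are quadratic forms on $V_\Lambda$. By first-order perturbation theory for symmetric matrices, the eigenvalue of index $k$ of the first with respect to the second is $\lambda_k+\tau q_k+o(\tau)$. This is less than $c\Lambda/2$. Requiring $v$ to be orthogonal to the $k$ preceding eigenvectors proves \eqref{first.order}.

The right-hand side of \eqref{domin} is summable in $k$, by \eqref{weyl} and $p>2$. So \eqref{first.order} and Fatou's lemma give
\begin{equation}\label{loss}
\limsup_{r\to0}\frac1\tau\sum_k\big(\omega(\lambda_k(\mu'))-\omega(\lambda_k)\big)_+\leq S(h):=p\sum_k\frac{(q_k)_-}{(1+\lambda_k)^{p+1}}.
\end{equation}

We now choose $h$. Let $\eta_\delta\geq0$ be smooth, of integral one, and supported within distance $\delta$ of $x_0$. Recall that $\lambda_n$ is the least positive eigenvalue. For $\alpha\in(0,1)$ set
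\[
h=(1+\alpha\lambda_n)\rho_0\,\eta_\delta-\frac\alpha2\Delta\eta_\delta.
\]
By \eqref{mass}, $t-1=\alpha\lambda_n\rho_0\tau+o(\tau)$. An eigenfunction $v$ with eigenvalue $\lambda$ satisfies $-\frac12\Delta v^2=|dv|^2-\lambda\rho v^2$, so
\begin{equation}\label{hv}
\int hv^2=\int\eta_\delta\Big((1+\alpha\lambda_n)\rho_0v^2+\alpha|dv|^2-\alpha\lambda\rho v^2\Big).
\end{equation}
As $\delta\to0$, the form $q$ therefore converges on each eigenspace to
\[
q^0(v)=(1-\alpha\lambda)|dv(x_0)|^2+\alpha\lambda(\lambda-\lambda_n)\rho_0v(x_0)^2.
\]
This is nonnegative if $\lambda\leq1/\alpha$, and it is always at least $-\alpha\lambda|dv(x_0)|^2$.

If a quadratic form is bounded below by $-P$ with $P\geq0$, the negative parts of its eigenvalues sum to at most $\operatorname{tr}P$. By \eqref{hv}, $q(v)\geq-C\lambda\int\eta_\delta(v^2+|dv|^2)$. So \eqref{tail} shows that the series $S(h)$ converges uniformly in $\delta$. Passing to the limit term by term and using \eqref{tail} again, we obtain
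\[
\lim_{\delta\to0}S(h)\leq p\,\alpha\sum_{\lambda_k>1/\alpha}\omega(\lambda_k)|d\phi_k(x_0)|^2\leq C\alpha^{p-1}.
\]
Since $p>2$, we can choose $\alpha$, and then $\delta$, so that $S(h)<\eps\alpha\lambda_n\rho_0$. Then \eqref{loss} gives \eqref{surg} for all small $r$. \qed

\section{Limits of sequences of metrics}

Let $\Sigma(M)$ be the set of $a\in\cA$ for which there are smooth metrics $g_j$ on $M$ with $\liminf_j\bl_k(g_j)\geq a_k$ for every $k$. A diagonal argument shows that $\Sigma(M)$ is closed, hence compact. Write $X\prec M$ if
\begin{equation}\label{prec}
M\approx X_1\#\cdots\#X_n\#Y
\end{equation}
for some closed surface $Y$, possibly a sphere.

\begin{proposition}\label{cpt.prop}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $X\prec M$ and $\mu$ is a probability measure on $X$ without atoms, then $\lambda(\mu)\in\Sigma(M)$.
\item If $a\in\Sigma(M)$ and $a\not\equiv0$, then $a\leq\lambda(\mu)$ for some such pair $(X,\mu)$, with $\mu$ charging every component.
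\end{enumerate}
\end{proposition}

\begin{proof}
(i) We may discard components of measure zero and assume $\lambda(\mu)\not\equiv0$. By Lemma~\ref{moll.lem}, we may also assume that $\mu$ has bounded density. Join the components by necks, and attach the handles or cross-caps that make up $Y$. Smoothing the density and letting $r\to0$ in \eqref{crude} gives the claim.

(ii) Take unit-area metrics $g_j$ as in the definition of $\Sigma(M)$, with area measures $\mu_j$, and fix $K$ with $a_K>0$. There is $\lambda>0$ such that, for large $j$,
\begin{equation}\label{few}
\text{no $K+1$ disjointly supported functions have Rayleigh quotients below $\lambda$.}
\end{equation}

A \emph{model} consists of a subsequence, a finite union $Z$ of closed conformal surfaces, a finite set $P\subset Z$, and embeddings $\iota_j\colon U_j\to M$. Here $U_j$ is the complement in $Z$ of coordinate disks about the points of $P$, with radii tending to zero. We require that:
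\begin{enumerate}[label=(\alph*)]
\item the conformal distortion of $\iota_j$ tends uniformly to $1$;
\item the components of $M\setminus\iota_j(U_j)$, called \emph{gaps}, are disks and annuli, attached in a pattern independent of $j$;
\item the area of each gap converges, and $\iota_j^*\mu_j$ converges weakly on $Z$ to a measure $\mu$ without atoms.
\end{enumerate}
Given (a) and (b), we can always arrange (c). First pass to a limit of $\iota_j^*\mu_j$ on compact subsets of $Z\setminus P$. By \eqref{few} and logarithmic cutoffs, this limit has at most $K$ atoms. Add them to $P$, which creates one disk gap for each atom, and let all radii tend to zero slowly enough.

Data satisfying (a) and (b) exist by the standard description of degenerating conformal structures; see~\cite{Hummel}, and~\cite{MS} for nonorientable surfaces. If the conformal classes subconverge modulo diffeomorphisms, take $Z=M$. Otherwise, when $\chi(M)<0$, the hyperbolic metrics subconverge to a punctured surface away from the collars of finitely many pinching geodesics. These collars are annuli or M\"obius bands of diverging modulus. Each M\"obius band is conformal to $\RP^2$ minus a shrinking disk, and we add this copy of $\RP^2$ to $Z$. When $\chi(M)=0$, a degenerating flat surface is either a long cylinder with its ends identified or a union of two long M\"obius bands. We take $Z=\Sph^2$ or $Z=\RP^2\sqcup\RP^2$ accordingly.

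In a model, let $n$ be the number of components of $Z$ charged by $\mu$, and let $n'$ be the number of gaps with positive limiting area. Logarithmic cutoffs near $P$ and \eqref{few} show that $n+n'\leq K$. Choose a model maximizing $2n+n'$. We claim that $n'=0$.

Suppose that a gap $G_j$ has limiting area $s>0$. Replacing the radii by their square roots enlarges it to a gap $G_j^+$, such that $G_j^+\setminus G_j$ consists of annuli of diverging modulus and vanishing area.

If $G_j$ is an annulus, identify $G_j^+$ conformally with $\Sph^1\times(0,T_j)$. The distance from $G_j$ to the ends tends to infinity. Suppose that the largest area of $G_j$ in a band of length one tends to zero. Divide the cylinder into $3(K+1)$ consecutive bands containing equal shares of the area of $G_j$. Their lengths diverge, so piecewise linear functions of the height contradict \eqref{few}. Hence suitable translates of $\mu_j$ subconverge to a nonzero measure on $\Sph^1\times\R$, a twice-punctured sphere. Add this sphere to $Z$ and restore (c). The area $s$ is now shared between the new sphere and the new gaps. Thus $2n+n'$ increases, unless the limit measure is a single atom of mass $s$. In that case we have another maximizing model, with a disk gap of limiting area $s$.

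We may therefore assume that $G_j$ is a disk. Identify $G_j^+$ conformally with the unit disk so that $0\in G_j$; then $G_j$ shrinks to $0$. Choose a smallest closed Euclidean disk containing area $s/2$ of $G_j$, and translate and dilate it to the unit disk. The rescaled measures subconverge to a nonzero measure on $\R^2$ whose atoms have mass at most $s/2$. Adding the sphere $\R^2\cup\{\infty\}$ to $Z$ increases $2n+n'$. This contradiction proves the claim.

It follows that $\mu(Z)=1$. Let $X$ be the union of the charged components; by (b), $X\prec M$. Since points have zero capacity and $\mu$ has no atoms, $\lambda_k(\mu)$ can be computed with test functions vanishing near $P$. Transplanting these by $\iota_j$ gives $\limsup_j\lambda_k(g_j)\leq\lambda_k(\mu)$.
\end{proof}

\section{Regularity of maximizing measures}

Fix $p>2$ and $F\colon\cA_p\to\R$ satisfying
\begin{equation}\label{lip}
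0\leq F(b)-F(a)\leq L\sum_k\big(\omega(a_k)-\omega(b_k)\big)\qquad\text{for }a\leq b.
\end{equation}
The truncations $F_j(a):=F(a_1,\dots,a_j,\infty,\infty,\dots)$ are continuous on $\cA$ and decrease with $j$. Their limit extends $F$ to a nondecreasing upper semicontinuous function $\cA\to[-\infty,\infty)$. By compactness,
\begin{equation}\label{dini}
F_*:=\max_{\Sigma(M)}F=\lim_{j\to\infty}\max_{\Sigma(M)}F_j,
\end{equation}
and this number is finite. We also assume that for every index $n$ and compact interval $I\subset(0,\infty)$ there is $c>0$ such that, for $a\in\cA_p$ and $1\leq t\leq2$,
\begin{equation}\label{ray}
F(ta)\geq F(a)+c(t-1)\qquad\text{whenever }a_n\in I\text{ and }|F(a)-F_*|\leq c.
\end{equation}

\begin{proposition}\label{reg.prop}
Let $X\prec M$, and let $\mu$ be a probability measure without atoms that charges every component of $X$. Suppose that $\lambda(\mu)\not\equiv0$ and $F(\lambda(\mu))=F_*$. Then $\mu=\rho\,dv$ with $\rho$ H\"older continuous. In addition:
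\begin{enumerate}[label=\textup{(\alph*)}]
\item if \eqref{lip} holds for every $p$, then $\rho$ is smooth;
\item if $F$ depends only on the numbers $\min\{a_k,A\}$ for some $A<\infty$, then $\rho g_0$ is smooth away from finitely many conical singularities;
\item if $F$ satisfies \eqref{order}, then $\rho>0$.
\end{enumerate}
\end{proposition}

The proposition reduces to the following lemma.

\begin{lemma}\label{EL.lem}
In this setting $\mu$ has a bounded density $\rho$. There are an orthonormal eigenbasis $\phi_k$ and weights $0\leq w_k\leq C\omega(\lambda_k)$, $k\geq n$, such that
\[
\sum_{k\geq n}w_k\phi_k^2\equiv1.
\]
In case \textup{(a)} the bound on $w_k$ holds for every $p$. In case \textup{(b)} only finitely many $w_k$ are nonzero. In case \textup{(c)} all $w_k$ are positive.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{reg.prop}]
Consider the $\ell^2$-valued maps $\Phi=(\sqrt{w_k}\phi_k)$ and $\Psi=(\sqrt{\lambda_kw_k}\phi_k)$. Summing \eqref{holder} over dyadic ranges shows that $\Phi\in C^{1,\theta}$ and $\Psi\in C^{0,\theta}$ for small $\theta>0$. Also $|\Psi|^2\geq\lambda_n>0$. Applying $\Delta$ to $|\Phi|^2=1$ in the sense of distributions gives
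\begin{equation}\label{rho}
\rho=|d\Phi|^2/|\Psi|^2,
\end{equation}
so $\rho\in C^{0,\theta}$.

If $\rho\in C^{l,\theta}$, Schauder estimates bound $\|\phi_k\|_{C^{l+2,\theta}}$ by a power of $1+\lambda_k$. In cases (a) and (b), \eqref{weyl} and \eqref{rho} then give $\rho\in C^{l+1,\theta}$. Hence $\rho$ is smooth.

In case (b), $\Phi$ has finitely many components, and in a conformal coordinate $|\partial_{\bar z}\Phi_z|\leq C\rho\leq C|\Phi_z|$. The map $\Phi$ is nonconstant on every component of $X$, since each has positive measure. By the Hartman--Wintner theorem~\cite{HW}, near each of its zeros $\Phi_z=z^l(E+o(1))$ for an integer $l\geq1$ and a vector $E\neq0$. So $\rho$ has finitely many zeros, and they are conical singularities.

In case (c), suppose that $\rho(x_0)=0$. By \eqref{rho}, $d\phi_k(x_0)=0$ for all $k$. Let $G$ be the Green function of $g_0$ on the component containing $x_0$. Let $\Gamma(y)$ be the derivative of $G(x,y)$ in a nonzero direction at $x=x_0$. Then $\Gamma$ is harmonic away from $x_0$, where it has a first-order pole. It belongs to $L^2(\mu)$, because $\rho(y)\leq C\operatorname{dist}(y,x_0)^\theta$. Green's formula gives $\lambda_k\int\Gamma\phi_k\,d\mu=0$ for all $k$. Thus $\Gamma$ is constant on the nonempty open subset of this component where $\rho>0$. This contradicts unique continuation.
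\end{proof}

\subsection{A penalized problem}

We begin the proof of Lemma~\ref{EL.lem}. By Lemma~\ref{moll.lem}, $\lambda_n(\mu)>0$. For $j\geq n$, regard
\[
\widetilde F_j(a):=F_j(a)+\min\{a_n,\lambda_n(\mu)\}
\]
as a symmetric function on $[0,\infty)^j$, by sorting its arguments. Let $G_j(a)$ be the average of $\widetilde F_j(e^{y_1}a_1,\dots,e^{y_j}a_j)$ against a smooth probability density supported in $(0,j^{-2})^j$. Then $G_j$ is bounded, continuous and nondecreasing, and it is smooth in those variables that are positive. By \eqref{lip}, $G_j-\widetilde F_j\to0$ uniformly, and
\begin{equation}\label{dG}
0\leq a_k\,\partial_kG_j(a)\leq C\omega(a_k),
\end{equation}
with $C$ independent of $j$.

Among probability densities $\rho\in L^2(X)$, maximize
\[
J_j(\rho)=G_j\big(\lambda_1(\rho),\dots,\lambda_j(\rho)\big)-\frac{\eps_j}2\int\rho^2\,dv-\|\rho-\mu\|_{W^{-4,2}}^2.
\]
For $\eps_j>0$ a maximizer $\rho_j$ exists, by weak compactness and upper semicontinuity. Lemma~\ref{moll.lem} provides competitors showing that
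\[
J_j(\rho_j)\geq F_*+\lambda_n(\mu)-o(1),
\]
provided $\eps_j\to0$ fast enough. On the other hand, $F_j(\lambda(\rho_j))\leq F_*+o(1)$ by Proposition~\ref{cpt.prop}(i) and \eqref{dini}. It follows that both penalty terms tend to zero and that
\begin{equation}\label{conv}
\rho_j\,dv\rightharpoonup\mu,\qquad F_j(\lambda(\rho_j))\to F_*,\qquad \lambda_n(\rho_j)\to\lambda_n(\mu).
\end{equation}
In particular $\rho_j$ charges every component for large $j$. Until we pass to the limit, $\lambda_k$ and $\phi_k$ refer to $\rho_j$, and the derivatives of $G_j$ are evaluated at its spectrum. Our averaging commutes with dilations, so \eqref{ray} and \eqref{conv} give
\begin{equation}\label{nondeg}
\sum_{k=n}^j\lambda_k\,\partial_kG_j\geq c>0.
\end{equation}

We derive the Euler--Lagrange equation by the usual convexity argument~\cite{Nad,PT}. Let $h=\tilde\rho-\rho_j$, where $\tilde\rho$ is another competitor. By Rellich's perturbation theory, there is an orthonormal eigenbasis, depending on $h$, for which the right derivative of $\lambda_k(\rho_j+sh)$ at $s=0$ is $-\lambda_k\int h\phi_k^2$. Maximality then gives
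\begin{equation}\label{varineq}
\int h\,(Z+\eps_j\rho_j-\psi_j)\,dv\geq0,\qquad Z=\sum_{k=n}^j\lambda_k\,\partial_kG_j\,\phi_k^2.
\end{equation}
Here $-\psi_j$ represents the derivative of $\|\rho-\mu\|_{W^{-4,2}}^2$ at $\rho_j$. Thus $\psi_j\to0$ in $W^{4,2}$, and hence in $C^2$.

As the eigenbasis varies, the functions $Z$ form a compact subset of a finite-dimensional space. The directions $h$ form a convex set. By the minimax theorem, a single $Z_j$ in the convex hull of the functions $Z$ satisfies \eqref{varineq} for all $h$. Diagonalizing on each eigenspace, we write it as a finite sum
\[
Z_j=\sum_{k\geq n}w_k\phi_k^2,\qquad 0\leq w_k\leq C\omega(\lambda_k),\qquad \sum_kw_k\geq c.
\]
The bounds follow from \eqref{dG} and \eqref{nondeg}. Indeed, the trace is preserved, and each $w_k$ lies between the least and the greatest of the numbers $\lambda_i\partial_iG_j$ with $\lambda_i=\lambda_k$, where we set $\partial_iG_j=0$ for $i>j$.

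By \eqref{varineq}, $Z_j+\eps_j\rho_j-\psi_j$ is at least a constant $c_j$, with equality where $\rho_j>0$. Integrating against $\rho_j$ shows that $c_j=\sum_kw_k+o(1)\geq c/2$. Divide $w_k$, $\eps_j$ and $\psi_j$ by $c_j$, without changing notation, and put $\Phi_j=(\sqrt{w_k}\phi_k)$. We obtain
\begin{equation}\label{GL}
\eps_j\rho_j=\big(1+\psi_j-|\Phi_j|^2\big)_+.
\end{equation}
We still have $\eps_j\to0$, $\psi_j\to0$ in $C^2$, and $w_k\leq C\omega(\lambda_k)$. Eigenfunctions of an $L^2$ density are continuous. So \eqref{GL} and elliptic regularity show in turn that $\rho_j$ is bounded, that it is Lipschitz, and that $\Phi_j\in C^2$.

\subsection{Proof of Lemma~\ref{EL.lem}}

We claim that $R_j:=\max\rho_j$ stays bounded. Suppose instead that $R_j\to\infty$ along a subsequence. We first show that
\begin{equation}\label{smallgrad}
\|d\Phi_j\|_\infty=o\big(\sqrt{R_j}\big).
\end{equation}
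By \eqref{tail}, the components with $\lambda_k>\Lambda$ contribute at most $C\Lambda^{1-p/2}\sqrt{R_j}$. The map formed by the remaining components has Laplacian of norm at most $2\Lambda\rho_j$, since $|\Phi_j|\leq2$ where $\rho_j>0$. By Green's formula and \eqref{rearr}, its gradient at $x$ is at most
\[
C\Lambda\bigg(\Big(R_j\int_{B_\delta(x)}\rho_j\,dv\Big)^{1/2}+\frac1\delta\bigg)
\]
for every small $\delta$. As $\mu$ has no atoms, $\limsup_j\sup_x\int_{B_\delta(x)}\rho_j\,dv$ tends to zero with $\delta$. Letting $j\to\infty$, then $\delta\to0$, and then $\Lambda\to\infty$ proves \eqref{smallgrad}.

Let $\rho_j(x_j)=R_j$, and let $B_j$ be the disk of radius $R_j^{-1/2}$ about $x_j$. By \eqref{GL} and \eqref{smallgrad}, the oscillation of $\eps_j\rho_j$ on $B_j$ tends to zero. Since $\int_{B_j}\rho_j\,dv\to0$, this disk contains a point where $\rho_j\leq R_j/2$. Hence $\eps_jR_j\to0$, and so $|\Phi_j(x_j)|\to1$. The function $|\Phi_j|^2-\psi_j$ has a minimum at $x_j$. At that point,
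\[
\tfrac12\Delta\psi_j\geq\tfrac12\Delta|\Phi_j|^2=R_j\sum_k\lambda_kw_k\phi_k^2-|d\Phi_j|^2\geq\big(\lambda_n(\mu)-o(1)\big)R_j.
\]
This contradiction proves the claim.

Thus $\mu=\rho\,dv$ with $\rho$ bounded, and $\lambda_k(\rho_j)\to\lambda_k(\mu)$ for all $k$. Along a subsequence the weights converge, and the eigenfunctions converge in $C^1$ to an orthonormal eigenbasis for $\mu$. By \eqref{tail}, $\Phi_j$ converges uniformly to the corresponding map $\Phi$. Equation \eqref{GL} gives $|\Phi|\geq1$ everywhere and $|\Phi|=1$ on the support of $\mu$. On the open set $\{|\Phi|>1\}$ the components of $\Phi$ are harmonic, so $|\Phi|^2$ is subharmonic there. This set contains no entire component of $X$, and the maximum principle shows that it is empty.

The bounds \eqref{dG} pass to the limiting weights, which settles case (a). In case (b), $\partial_kG_j=0$ when $a_k>\max\{A,\lambda_n(\mu)\}$, so only finitely many weights survive.

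In case (c), fix $k\geq n$. The eigenvalue $\lambda_k(\rho_j)$ stays in a compact interval $[s,s']\subset(0,\infty)$. By \eqref{weyl}, at most $N$ eigenvalues lie below $2s'$, with $N$ independent of $j$. For large $j$ and every $i$ with $\lambda_i=\lambda_k$, condition \eqref{order} therefore gives
\[
\lambda_i\,\partial_iG_j\geq\min\{t\kappa_l(t)\mid l\leq N,\ s\leq t\leq2s'\}>0.
\]
The normalizing constants $c_j$ are bounded, again by \eqref{weyl}. So the limiting weight $w_k$ is positive. \qed

\section{Proofs of Theorems~\ref{fin.thm} and~\ref{inf.thm}}

We begin with an argument common to both theorems. Let $F$ satisfy \eqref{lip} and \eqref{ray}. Since $F$ is nondecreasing, its maximum on $\Sigma(M)$ is attained at a nonzero sequence. Propositions~\ref{cpt.prop} and~\ref{reg.prop} then give $X\prec M$ and a probability measure $\mu=\rho\,dv$, with $\rho$ continuous, such that $F(\lambda(\mu))=F_*$.

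Apply Proposition~\ref{surg.prop} at a point where $\rho>0$. For $1\leq t\leq2$ and $s\leq s'$ we have $\omega(ts)-\omega(ts')\leq2(\omega(s)-\omega(s'))$. Comparing $t\lambda(\mu')$ and $t\lambda(\mu)$ with their termwise minimum, we get
\begin{equation}\label{gain}
F(\bl(\mu'))\geq F(t\lambda(\mu))-2L\eps(t-1)\geq F_*+(c-2L\eps)(t-1)>F_*
\end{equation}
for small $\eps$. This holds for a cross-cap and for a handle. If the surface $Y$ in \eqref{prec} were not a sphere, one of the two choices would give $X'\prec M$. Then \eqref{gain} would contradict Proposition~\ref{cpt.prop}(i). Hence
\begin{equation}\label{full}
M\approx X_1\#\cdots\#X_n.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{fin.thm}]
Let $\mathcal B\subset\R^m$ be the closure of the set of vectors $(\bl_1(g),\dots,\bl_m(g))$ for smooth $g$ on $M$. It is compact. Given $b\in\mathcal B\setminus\{0\}$, put
\[
F(a)=\min\Big\{T,\ \min_{k\leq m,\ b_k>0}\frac{a_k}{b_k}\Big\},
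\]
where $T$ is more than four times the largest value of the inner minimum on $\Sigma(M)$. Then $F_*\geq1$, and $F$ satisfies \eqref{lip}, \eqref{ray} and the hypothesis of Proposition~\ref{reg.prop}(b). By \eqref{full}, the metric $\rho g_0$ has the properties required in (ii). If $b_1>0$, then $\lambda_1(\mu)>0$, so $X$ is connected. For $b=0$, (ii) is trivial.

Let $N$ be $\RP^2$ or $\T^2$. The corresponding surface in \eqref{gain} satisfies $X'\prec M\#N$. By Proposition~\ref{cpt.prop}(i), some smooth metric $g'$ on $M\#N$ has $\bl_k(g')>b_k$ whenever $b_k>0$. When $b_k=0$ this inequality is automatic. Thus the open sets
\[
\{b\in\R^m\mid\bl_k(g')>b_k+\eps\text{ for all }k\leq m\},
\]
indexed by $g'$ and $\eps>0$, cover $\mathcal B$. A finite subcover gives (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fin.cor}]
Apply Theorem~\ref{fin.thm}(ii) to a limit $b$ of a maximizing sequence. Under (a) we have $b_1>0$, so $n=1$. Under (b), suppose that $n\geq2$, and join the components by $n-1$ necks. By Lemma~\ref{crude.lem}, $\bl_1$ rises from $0$ to at least $cr$, while each of $\bl_2,\dots,\bl_m$ drops by at most $Cr^2$. For small $r$ we get a bounded density on $M$ at which $F$ exceeds its supremum over smooth metrics. This is impossible, so $n=1$.
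\end{proof}

\begin{proof}[Proof of Theorem~\ref{inf.thm}]
Condition \eqref{order} implies \eqref{lip} and \eqref{ray}. Suppose that $n\geq2$ in \eqref{full}. Join the components by $n-1$ necks, and let $\mu'$ be the restriction of $\mu$, which has mass $1-O(r^2)$. Let $a$ be the termwise minimum of $\lambda(\mu)$ and $\bl(\mu')$, so that $a_1=0$. By Lemma~\ref{crude.lem} and \eqref{order},
\[
F(\bl(\mu'))\geq F(a)+\int_0^{cr}\kappa_1(t)\,dt\geq F_*-Cr^2+c'r.
\]
For small $r$ this contradicts Proposition~\ref{cpt.prop}(i). So $X\approx M$, and Proposition~\ref{reg.prop} gives the stated regularity and positivity of $\rho$. Approximation by smooth metrics, as in Section~\ref{prelim}, shows that $F_*=\cF(M)$. Applied to \eqref{gain}, it also gives the two strict inequalities.
\end{proof}

\section{Proof of Theorem~\ref{sharp.thm}}

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[1.1,\infty)$. Put $\Lambda_j=2^{j!}$ and
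\[
f(t)=e^{-t}+\sum_{j\geq1}\Lambda_j^{-p}\chi(t/\Lambda_j).
\]
Then $F(a)=-\sum_kf(a_k)$ is increasing of order $p$. Let $\mu=\rho\,dv$ be a probability measure on $M$ with continuous density. It suffices to find a bounded probability density $\rho'$ with a smaller value of $\sum_kf(\lambda_k)$.

On the unit square centered at $0$, let $\beta$ be the probability density proportional to $(s^2+|z|^2)^{-2}$. It describes a round sphere with a hole of fixed shape that shrinks as $s\to0$. So its first nonzero Neumann eigenvalue tends to $8\pi$, and we fix $s$ for which it exceeds $7\pi$. Next choose a square $S\subset M$, on which we may take $g_0$ to be Euclidean, and a constant $\rho_0>0$, such that $|\rho-\rho_0|\leq\frac1{100}\rho_0\min\beta$ on $S$.

For large $j$ write $\Lambda=\Lambda_j$. Divide $S$ into equal square cells of side $\ell$, with $\rho_0\ell^2=(6\pi+o(1))/\Lambda$. On the cell with center $z_0$ put
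\[
\rho'(z)=\rho(z)+\rho_0\big(\beta((z-z_0)/\ell)-1\big),
\]
and put $\rho'=\rho$ outside $S$. Then $0\leq\rho'\leq C\rho$, so the new eigenvalues satisfy $\lambda_k'\geq c\lambda_k$. On each cell, $\rho'-\rho$ annihilates affine functions. We estimate three groups of terms in $f$.

\emph{The $j$-th term.} The first nonzero Neumann eigenvalue of each cell is at least $7\pi/(1.01\rho_0\ell^2)>1.1\Lambda$. For $t\in[\Lambda,1.1\Lambda]$, Neumann bracketing and Weyl's law on $M\setminus S$ bound the number of $\lambda_k'\leq t$ by
\[
\frac{\rho_0|S|\Lambda}{6\pi}+\frac{(1-\mu(S))\,t}{4\pi}+o(\Lambda).
\]
The number of $\lambda_k\leq t$ is $t/4\pi+o(\Lambda)$, and $\mu(S)\geq0.99\rho_0|S|$. Hence the contribution of the $j$-th term decreases by at least $c\Lambda^{1-p}$.

\emph{The later terms.} By \eqref{weyl}, their total contribution for $\rho'$ is at most $C\sum_{i>j}\Lambda_i^{1-p}=o(\Lambda^{1-p})$.

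\emph{The earlier terms and the exponential.} Since $p<2$, we can choose $\gamma>0$ and $\theta\in(0,1)$ with $8\gamma-\frac{1+\theta}2<1-p$. Put $A=\Lambda^\gamma$. The sum $f_0$ of these terms has Lipschitz constant bounded independently of $j$, and for large $j$ it equals $e^{-t}$ on $[cA,\infty)$. So the indices with $\lambda_k>A$ contribute $o(\Lambda^{1-p})$.

For the other indices, the Poincar\'e inequality and Taylor's formula on each cell give
\[
\Big|\int u_1u_2(\rho'-\rho)\Big|\leq C\ell\|u_1\|_{W^{1,2}}\|u_2\|_{W^{1,2}},\qquad
\Big|\int v^2(\rho'-\rho)\Big|\leq C\ell^{1+\theta}\|v\|_{C^{1,\theta}}^2.
\]
Split $u=v+w$ as in \eqref{split}, with $v\in V_{2A}$. Using \eqref{holder}, Young's inequality and $A\ell\to0$, we find
\[
\int u^2\rho'\leq(1+CA^6\ell^{1+\theta})\|v\|^2+A^{-1}D(w).
\]
Thus $\lambda_k'\geq\lambda_k-CA^7\ell^{1+\theta}$ for each of the $O(A)$ indices with $\lambda_k\leq A$. Their contribution increases by at most $CA^8\ell^{1+\theta}=o(\Lambda^{1-p})$.

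Adding the three estimates gives $\sum_kf(\lambda_k')<\sum_kf(\lambda_k)$ for large $j$. \qed

\end{document}
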